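# Decoupling without loss below the critical exponent, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ℓ² decoupling inequality for positively curved $C^3$ hypersurfaces in $\mathbb R^n$ holds with a constant independent of the scale, for every $n\ge2$ and every $2<p<2(n+1)/(n-1)$. This range is optimal. It follows that the discrete restriction conjecture of Córdoba and Latorre and Bourgain's conjecture on lossless periodic Strichartz estimates hold in all dimensions. We also obtain uniform $L^p$ bounds for toral eigenfunctions and, through a criterion of Burq and Zhu, their observability conjecture.

## 1. Introduction

Throughout, $n=d+1$ and
$$p_d=\frac{2(d+2)}d=\frac{2(n+1)}{n-1}.$$

Córdoba and Latorre [CL] proved a uniform $L^4$ bound for exponential sums with separated frequencies on a circle. They conjectured an analogue for spheres in $\mathbb R^n$ at $p=2n/(n-1)$. Earlier, Bourgain [B1] conjectured that Schrödinger waves on $\mathbb T^d$ with $L^2$ data belong to $L^p$ for all $p<p_d$. The decoupling theorem of Bourgain and Demeter [BD] gives both statements up to an arbitrarily small power of the frequency. We remove this loss from the decoupling theorem itself.

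### The result

For $D\ge1$, let $\Phi_d(D)$ be the class of $\phi\in C^3(\mathbb R^d)$ with
$$\phi(0)=0,\qquad \nabla\phi(0)=0,\qquad D^{-1}I\le\nabla^2\phi\le DI,\qquad |\nabla^3\phi|\le D .$$
Let $\mathcal D_s$ be the set of dyadic subcubes of $[0,1)^d$ of side $2^{-s}$. We call $s$ their *level*. For $\tau\in\mathcal D_s$ with centre $\xi_\tau$, put
$$\Gamma_\tau=\{(\xi,\zeta):\ |\xi-\xi_\tau|_\infty\le2^{-s},\ |\zeta-\phi(\xi)|\le D4^{-s}\}.$$
A *family of level $S$* consists of functions $f_\theta\in L^p(\mathbb R^n)$, $\theta\in\mathcal D_S$, with spectrum (Fourier support) in $\Gamma_\theta$. A measurable set $U$ is *$\sigma$-sparse at scale $R$* if $|U\cap X|\le\sigma|X|$ for every ball $X$ of radius $R$.

**Theorem 1.** *Let $d\ge1$, $D\geq1$ and $2<p<p_d$. There are $C,c>0$, depending only on $d,p,D$, such that for every $\phi\in\Phi_d(D)$, every $S\ge0$ and every family of level $S$,*
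$$\Big\|\sum_\theta f_\theta\Big\|_p\le C\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}.\tag{1.1}$$
*Moreover, if $U$ is $\sigma$-sparse at scale $2^S$, then*
$$\Big\|\sum_\theta f_\theta\Big\|_{L^p(U)}\le C\sigma^c\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}.\tag{1.2}$$

Inequality (1.1) fails at $p=p_d$, where the major arcs of the quadratic Weyl sum produce a well-known logarithmic divergence.

**Corollary 2.** *Let $d\ge1$ and $2\le p<p_d$.*

**(a)** *Let $\xi_k$ be finitely many points on the sphere of radius $R$ in $\mathbb R^n$, and let $M=\sup_j\#\{k:|\xi_k-\xi_j|\le R^{1/2}\}$. For every unit cube $Q$,*
$$\Big\|\sum_k a_ke^{2\pi i\xi_k\cdot z}\Big\|_{L^p(Q)}\le C_{n,p}M^{1/2}\Big(\sum_k|a_k|^2\Big)^{1/2}.$$
*The case $p=2n/(n-1)$ is Conjecture 2 of [CL].*

**(b)** *On every $d$-dimensional flat torus $\mathbb T$, rational or irrational,*
$$\|e^{it\Delta}u\|_{L^p([0,1]\times\mathbb T)}\le C_{\mathbb T,p}\|u\|_{L^2(\mathbb T)}.$$

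**(c)** *Every Laplace eigenfunction $u$ on an $n$-dimensional flat torus of volume one satisfies $\|u\|_p\le C_{n,p}\|u\|_2$.*

**(d)** *On the standard torus $\mathbb T^d$, let $V$ be a bounded real potential and let $\Omega\subset\mathbb R\times\mathbb T^d$ have positive measure. Then*
$$\|u\|_{L^2(\mathbb T^d)}\le C_{V,\Omega}\|e^{it(\Delta-V)}u\|_{L^2(\Omega)}.$$
*This is Conjecture 1.1 of [BZ].*

For $n\geq3$, part (c) proves Bourgain's eigenfunction conjecture [B2] for $p<2(n+1)/(n-1)$. The conjectured range of uniform boundedness, $p<2n/(n-2)$, is larger, and we do not reach it.

### Previous results

Bourgain and Demeter [BD] proved (1.1) for $p\le p_d$ with the constant $C_\varepsilon2^{\varepsilon S}$.

For $d=1$, lossless $L^4$ bounds are classical [Z], and Guth, Maldague and Wang [GMW] obtained a logarithmic loss at $p=6$. In 2026, Deng, Fan, Guo, Guo and Luo [DFGGL] proved (b) for $d=1$; see also Li and Yung [LY]. Xie and Zhang [XZ] proved (c) on the standard $\mathbb T^2$, and Du [Du] proved (1.1) for the parabola.

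For $d=2$, logarithmic losses in (b) at $p=4$ are due to Herr and Kwak [HK] on the standard torus, and to Wang and Xiong [WX] on rectangular tori. For large $p$, where the sharp bound is a positive power of the frequency, the $\varepsilon$ has been removed from Strichartz estimates [B1, BD, KV] and from eigenfunction estimates [P].

To my knowledge, for $d\ge2$ none of (1.1), (a), (b), (c) was known for any $p>2$. Even the uniform integrability of $|e^{it\Delta}u|^2$ is posed as an open problem in [BZ].

### The method

We use induction on the dimension; the stronger statement (1.2) is what makes the induction close. We measure the complexity of a set of frequencies by the number of thin slabs needed to cover it.

If few slabs suffice, the lower-dimensional theorem shows that $|f|^2$ is dominated by a square function. If no slab carries much mass, orthogonality shows that this square function is small (Section 3). Comparing the two facts, we find in any counterexample a window of scales on which the complexity is large but controlled (Section 4).

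On this window the logarithm of the complexity is superadditive. For $p<p_d$, the multilinear Kakeya inequality forces it to grow sublinearly, and this leads to a contradiction (Section 5). Section 6 deduces (1.2).

Several ingredients are adapted from earlier work. Lemma 4 is a high–low estimate in the spirit of [GMW]. The iteration in Lemma 11 is the ball inflation of Bourgain and Demeter. The iteration in Section 6 follows the proof of refined decoupling in [GIOW]. Measuring losses by complexity rather than by scale is related to the planar diameter-free estimates of Cushman, Demeter and Wu [CDW]. The only deep result used to prove Theorem 1 is Guth's endpoint multilinear Kakeya inequality [G].

## 2. Preliminaries

Fix $d$. If $d\ge2$, **assume Theorem 1 in dimension $d-1$**, for all $D$ and all exponents below $p_{d-1}$. Note that $p_d<p_{d-1}$.

Fix $D$ and $2<p<p_d$, and put $q=p/2$. Constants $C,c>0$ depend only on $d,p,D$ and may change from line to line. Points of $\mathbb R^n$ are written $z=(x,y)\in\mathbb R^d\times\mathbb R$. Vectors $(x,0)$ are called *horizontal*.

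Given a family of level $S$ and $A\subset\mathcal D_S$, write $f_A=\sum_{\theta\in A}f_\theta$, and $f=f_{\mathcal D_S}$. We identify $A$ with the union of its cubes. We write $A[s]$ for the set of cubes of level $s$ that meet $A$.

**A flexible form.** Theorem 1 implies the same estimates for functions with spectra in sets
$$\{|\xi-\xi_k|\le C\delta,\ |\zeta-\phi(\xi)|\le C\delta^2\},\qquad 0<\delta\le1 .$$
Here $|\xi_k|\le C$, each $\delta$-ball contains $O(1)$ of the $\xi_k$, sparseness is at scale $1/\delta$, and the normalization of $\phi$ is relaxed to $|\nabla\phi(0)|\le C$. To see this, group the $\xi_k$ into dyadic cubes of side a large multiple of $\delta$, and enlarge $D$. Then treat $O(1)$ unit cubes separately, by a translation and a bounded shear.

**Rescaling.** If $Q\in\mathcal D_s$ has lower corner $\xi_0$, then
$$\phi_Q(\xi)=4^s\big[\phi(\xi_0+2^{-s}\xi)-\phi(\xi_0)-2^{-s}\xi\cdot\nabla\phi(\xi_0)\big]$$
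belongs to $\Phi_d(D)$. A modulation and a linear change of variables, normalized to be an isometry of $L^p$, turn $(f_\theta)_{\theta\subset Q}$ into a family of level $S-s$ for $\phi_Q$. We call this *rescaling $Q$*. It lowers all levels by $s$, and it respects the norms $|\cdot|_\tau$, square functions and slabs defined below.

**Localization.** Fix a positive even Schwartz function $\psi$ on $\mathbb R^n$ with $\|\psi\|_p=1$ and with spectrum in a sufficiently small ball about $0$. Let $\tau\in\mathcal D_s$ with $s<S$. On the spectrum of $f_{A\cap\tau}$ we have $|\xi-\xi_\tau|_\infty\le\frac342^{-s}$ and $|\zeta-\phi(\xi)|\le\frac D44^{-s}$. Therefore
$$\psi\big((\cdot-z)/R\big)f_{A\cap\tau}\ \text{ has spectrum in }\Gamma_\tau\quad\text{whenever }R\ge4^s.\tag{2.1}$$

### Square functions

For $\tau\in\mathcal D_s$ put
$$v_\tau=\nabla\phi(\xi_\tau),\qquad\gamma_\tau=(-v_\tau,1),\qquad|z|_\tau=2^{-s}|x+yv_\tau|+4^{-s}|y| .$$
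Let $W_\tau$ be the probability density $c_d\,2^{-s(d+2)}(1+|z|_\tau)^{-d-2}$, and define
$$g_s^A=\sum_{\tau\in\mathcal D_s}|f_{A\cap\tau}|^2*W_\tau .$$
We omit $A$ when $A=\mathcal D_S$.

If $\tau'\subset\tau$ have levels $t\ge s$, then
$$|z|_{\tau'}\le C2^{s-t}|z|_\tau,\qquad W_{\tau'}*W_\tau\le CW_{\tau'}.\tag{2.2}$$
The first bound follows from $|v_\tau-v_{\tau'}|\le C2^{-s}$. For the second, if $|w|_{\tau'}\le\frac12(1+|z|_{\tau'})$, then $W_{\tau'}(z-w)\le CW_{\tau'}(z)$. Otherwise the first bound gives $W_\tau(w)\le CW_{\tau'}(z)$.

The usual reproducing formula gives $|h|^2\le C|h|^2*W_\tau$ when $h$ has spectrum in $\Gamma_\tau$. Any function $u=h*W_\tau$ with $h\ge0$ satisfies
$$u(z+w)\le(1+|w|_\tau)^{d+2}u(z).\tag{2.3}$$
So $u$ changes by a bounded factor along segments of length $O(4^s)$ in the direction $\gamma_\tau$.

Call $g\geq0$ *flat at scale $R$* if $g(z+w)\le C(1+|w|/R)^{d+2}g(z)$. By (2.3), $g_s^A$ is flat at scale $2^s$. If $g$ is flat and $V$ is $\sigma$-sparse at the same scale, then
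$$\|g\|_{L^q(V)}\le C\sigma^{1/q}\|g\|_q.\tag{2.4}$$

We also need local orthogonality. Let $\Pi\subset\mathbb R^n$ be a subspace. Suppose that the projections to $\Pi$ of the spectra of bounded functions $h_k$ lie in balls of radius $C/R$, with $O(1)$ centres in any ball of radius $1/R$. When the square below is expanded against $\psi(w/R)$, each $k$ interacts with only $O(1)$ indices. Hence
$$\operatorname*{avg}_{w\in\Pi,\,|w|\le R}\Big|\sum_kh_k(z+w)\Big|^2\le CR^{-\dim\Pi}\int_\Pi\sum_k|h_k(z+w)|^2\psi(w/R)\,dw.\tag{2.5}$$
In particular, if $X$ is a ball of radius $2^s$ in $\mathbb R^n$ or in a horizontal hyperplane, then
$$\operatorname{avg}_X|f_A|^2\le C\inf_Xg_s^A.\tag{2.6}$$
By Chebyshev's inequality, for $\Lambda\ge0$,
$$\{|f_A|^2>\Lambda g_s^A\}\ \text{ is }\tfrac C{1+\Lambda}\text{-sparse at scale }2^s.\tag{2.7}$$

### Slabs

An affine hyperplane $H\subset\mathbb R^d$ (a point, if $d=1$) *hits* $\tau$ if it meets $\nabla\phi(\tau)$. The *$s$-slab* of $H$ is the union of the cubes of level $s$ that it hits. A set $A$ is **$(s,b)$-covered** if it lies in a union of at most $e^b$ $s$-slabs.

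The map $\nabla\phi$ is a bi-Lipschitz bijection of $\mathbb R^d$. Using parallel hyperplanes at spacing $c2^{-s}$, we see that for $\lambda\ge1$,
$$\{\tau\in\mathcal D_s:\operatorname{dist}(v_\tau,H)\le\lambda2^{-s}\}\ \text{ lies in at most }C\lambda\ \ s\text{-slabs}.\tag{2.8}$$
Thus an $s$-slab lies in one $t$-slab if $t\le s$, and in $C2^{t-s}$ of them if $t\ge s$.

### Domination

For nonnegative functions $u,v$ and $b\ge0$, write $u\prec_bv$ if
$$\|(u-\Lambda v)_+\|_q\le Ce^{Cb}(1+\Lambda)^{-c}\qquad\text{for all }\Lambda\ge0 .$$
We write $\prec$ for $\prec_0$. The relation holds, for example, if $u\le Ce^{Cb}v$ and $\|v\|_q\le C$. It is preserved by combinations with nonnegative weights of sum at most $1$, by convolution with a positive measure of mass $O(1)$, and by minima of $O(1)$ functions.

It is also transitive, with a change of constants, because
$$(u-\Lambda_1\Lambda_2w)_+\le(u-\Lambda_1v)_++\Lambda_1(v-\Lambda_2w)_+$$
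and we may take $\Lambda_1$ to be a small power of $\Lambda_2$. We only use chains of absolutely bounded length.

Finally, for any measurable $U$ and $\ell\ge1$, taking $\Lambda=e^{C(b+\ell)}$ shows that
$$u\prec_bv,\quad\|u\|_{L^q(U)}\ge e^{-\ell}\quad\Longrightarrow\quad\|v\|_{L^q(U)}\ge e^{-C(b+\ell)}.\tag{2.9}$$

## 3. Four lemmas on square functions

The first lemma is the only place where the induction hypothesis is invoked.

**Lemma 3 (few slabs).** *Let $t\le S$. Suppose that $A$ is $(t,b)$-covered and that $\sum_{\tau\in\mathcal D_t}\|f_{A\cap\tau}\|_p^2\le m$. Then $|f_A|^2/m\prec_bg_t^A/m$.*

*Proof.* Normalize $m=1$. By splitting $A[t]$ into at most $e^b$ parts and using Cauchy–Schwarz, we may assume that $A$ lies in the $t$-slab of one hyperplane $H$. If $d=1$, the slab has $O(1)$ cubes, so $|f_A|^2\le Cg_t^A$ and we are done.

Let $d\ge2$ and $\delta=2^{-t}$. Rotate $\mathbb R^d$ so that $H=\{v_d=\lambda\}$, where $|\lambda|\le C$, and write $\xi=(\xi',\xi_d)$. Define $\xi^*=\xi^*(\xi')$ and $\phi^\flat$ by
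$$\partial_d\phi(\xi',\xi^*)=\lambda,\qquad\phi^\flat(\xi')=\phi(\xi',\xi^*)-\lambda\xi^* .$$
The function $\xi^*$ has bounded first and second derivatives. We have $\nabla\phi^\flat(\xi')=\nabla_{\xi'}\phi(\xi',\xi^*)$, and $(\nabla^2\phi^\flat)^{-1}$ is the upper left block of $(\nabla^2\phi)^{-1}$. So the flexible form of Theorem 1 in dimension $d-1$ applies to $\phi^\flat$, with uniform constants.

If $H$ hits $\tau\in\mathcal D_t$, then on $\Gamma_\tau$ we have $|\xi_d-\xi^*(\xi')|\le C\delta$. It follows that
$$|\zeta-\lambda\xi_d-\phi^\flat(\xi')|\le C\delta^2 .$$
Moreover, each $\delta$-ball contains $O(1)$ of the points $\xi_\tau'$ for these $\tau$.

For $w\in\mathbb R$ define the slice $h^w(x',y)=h(x',w-\lambda y,y)$. Then $f^w_{A\cap\tau}$ has spectrum in
$$\{|\xi'-\xi'_\tau|\le C\delta,\ |\zeta'-\phi^\flat(\xi')|\le C\delta^2\}.$$
Let $V=\{|f_A|^2>\Lambda g_t^A\}$. By (2.5) on the slice and the flatness of $g_t^A$, each slice $V^w$ is $C/(1+\Lambda)$-sparse at scale $1/\delta$. The induction hypothesis gives
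$$\|f_A^w\|_{L^p(V^w)}^2\le C(1+\Lambda)^{-c}\sum_\tau\|f^w_{A\cap\tau}\|_p^2 .$$
Taking $L^q(dw)$ norms yields $\|f_A\|_{L^p(V)}^2\le C(1+\Lambda)^{-c}$. ∎

**Lemma 4 (no heavy slab).** *Let $t\le S$ and put $w_\tau=\|f_{A\cap\tau}\|_p^2$ for $\tau\in\mathcal D_t$. Suppose that $\sum_\tau w_\tau\le1$, and that $\sum_{\tau\subset\Sigma}w_\tau\le e^{-b}$ for every $t$-slab $\Sigma$. Then, for every measurable $U$,*
$$\|g_t^A\|_{L^q(U)}\le C\|g_S^A\|_{L^q(U)}+Ce^{-cb}.$$

*Proof.* Let $\chi$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Write
$$|f_{A\cap\tau}|^2*W_\tau=l_\tau+h_\tau,$$
where $l_\tau$ is obtained by applying the multiplier $\chi(2^S|\xi|)$. This multiplier annihilates $f_\theta\overline{f_{\theta'}}$ unless $|\xi_\theta-\xi_{\theta'}|\le C2^{-S}$. Hence (2.2) and (2.3) give $|l_\tau|\le Cg_S^{A\cap\tau}$. It remains to prove $\|\sum h_\tau\|_q\le Ce^{-cb}$.

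We have $\|h_\tau\|_q\le Cw_\tau$. On the spectrum of $h_\tau$ we have $|\xi|\ge2^{-S}$ and
$$|\zeta-\xi\cdot v_\tau|\le C2^{-t}|\xi|+2D4^{-S}\le C_02^{-t}|\xi| .$$
So $h_\tau$ is fixed by the operator $P_\tau$ with symbol
$$\chi_\tau(\xi,\zeta)=\chi\Big(\frac{\zeta-\xi\cdot v_\tau}{2C_02^{-t}|\xi|}\Big).$$
These symbols are linear images of the single Mikhlin multiplier $\chi(\zeta/|\xi|)$. The $P_\tau$ are therefore uniformly bounded on $L^r$ for each $1<r<\infty$.

If $\chi_\tau(\xi,\zeta)\ne0$, then $v_\tau$ is within $C2^{-t}$ of the hyperplane $\{v:\xi\cdot v=\zeta\}$. By (2.8), $\sum_\tau w_\tau|\chi_\tau|^2\le Ce^{-b}$.

Consider the operator $(k_\tau)\mapsto\sum_\tau w_\tau P_\tau k_\tau$ from $L^r(w\times dz)$ to $L^r(dz)$. Its norm is $O_r(1)$ by the triangle inequality. For $r=2$ its norm is at most $Ce^{-b/2}$, by Plancherel and Cauchy–Schwarz. By interpolation its norm for $r=q$ is at most $Ce^{-cb}$. Apply it to $k_\tau=h_\tau/w_\tau$. ∎

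**Lemma 5 (averaging).** *Let $k\le n$. For $1\le j\le k$ let $w^j_\tau\ge0$ be weights with $\sum_\tau w^j_\tau\le1$, and let $u^j_\tau\ge0$ satisfy $\|u^j_\tau\|_q\le1$. Then*
$$\min_j\sum_\tau w^j_\tau u^j_\tau\ \prec\ Y:=\sum_{\tau_1,\dots,\tau_k}w^1_{\tau_1}\cdots w^k_{\tau_k}\min_ju^j_{\tau_j}.$$

*Proof.* Put $M=(\sum_{j,\tau}w^j_\tau(u^j_\tau)^q)^{1/q}$, so that $\|M\|_q\le k$. For $\lambda\ge1$ put $a_j=\sum_\tau w_\tau^j\min(u^j_\tau,\lambda M)$. Then
$$\sum_\tau w^j_\tau u^j_\tau\le a_j+\lambda^{1-q}M,\qquad\prod_ja_j\le(\lambda M)^{k-1}Y .$$
By the second inequality, either $\min_ja_j\le M/\lambda$ or $\min_ja_j\le\lambda^{2k-2}Y$. The left side in the lemma is thus at most $\lambda^{2k-2}Y+(\lambda^{-1}+\lambda^{1-q})M$. ∎

A probability measure $\mu$ on $\mathcal D_S$ **controls** the family if
$$\|f_A\|_p^2\le\mu(A)\qquad\text{for all }A\subset\mathcal D_S .$$
Cubes of mass zero are always discarded. For a controlled family and $s\le t\le S$, Lemma 3 and (2.2) give
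$$g_s^A\prec_bg_t^A\quad\text{if }A\cap\tau\text{ is }(t,b)\text{-covered for every }\tau\in\mathcal D_s.\tag{3.1}$$

**Lemma 6 (two sets).** *Suppose that $\mu$ controls the family, and let $t\le S$. Then*
$$\min(|f_A|^2,|f_{A'}|^2)\prec_bg_t^{A'}$$
*in each of the following situations.*

**(a)** *$A$ is $(t,b)$-covered.*

**(b)** *There are levels $r\le s\le t\le2s-r$ such that $A$ and $A'$ are $(s,b)$-covered, and $|v_\tau-v_{\tau'}|\ge2^{-r}$ for all $\tau\in A[s]$ and $\tau'\in A'[s]$.*

*Proof.* (a) By Lemma 3 we may replace $|f_A|^2$ by $g_t^A$. With $V=\{|f_{A'}|^2>\Lambda g_t^{A'}\}$,
$$\min(g_t^A,|f_{A'}|^2)\le g_t^A1_V+\Lambda g_t^{A'} .$$
Now use (2.7) and (2.4).

(b) By Lemma 3 we may replace the left side by $\min(g_s^A,g_s^{A'})$. Fix $\tau\in A[s]$ and $\tau'\in A'[s]$, and put
$$m=\mu(A'\cap\tau'),\qquad u=\frac{|f_{A\cap\tau}|^2*W_\tau}{\mu(A\cap\tau)},\qquad u'=\frac{|f_{A'\cap\tau'}|^2*W_{\tau'}}m .$$
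By Lemma 5 it suffices to prove $\min(u,u')\prec g_t^{A'\cap\tau'}/m$.

Write $\gamma_\tau-\gamma_{\tau'}=\rho\omega$, where $\omega$ is a horizontal unit vector and $\rho\ge2^{-r}$. Put $R=2^t/\rho\le4^s$ and
$$\bar u(z)=\operatorname*{avg}_{|\lambda|\le R}u'(z+\lambda\gamma_\tau).$$
On a segment $I=z+[0,R]\gamma_\tau$ we have $\bar u\ge\frac12\operatorname{avg}_Iu'$. So $V=\{u'>\Lambda\bar u\}$ occupies at most a fraction $2/\Lambda$ of $I$. Since $u$ changes by a bounded factor on $I$, we get $\|u1_V\|_q\le C(1+\Lambda)^{-1/q}$. Thus $\min(u,u')\prec\bar u$.

By (2.3) for $\tau'$,
$$\bar u(z)\le C\operatorname*{avg}_{|\lambda|\le2^t}u'(z+\lambda\omega).$$
Split $A'\cap\tau'$ into columns $A_k$, $k\in\mathbb Z$, by sorting its cubes $\tau''$ of level $t$ according to $k=\lfloor2^t\omega\cdot\xi_{\tau''}\rfloor$. By (2.5) with $\Pi=\mathbb R\omega$,
$$\bar u\le\frac Cm\sum_k|f_{A_k}|^2*\psi_\omega*W_{\tau'},$$
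where $\psi_\omega$ is the measure $2^{-t}\psi(2^{-t}w)\,dw$ on $\mathbb R\omega$.

Let $J=\nabla^2\phi(\xi_{\tau'})$. Then
$$v_{\tau''}=v_{\tau'}+J(\xi_{\tau''}-\xi_{\tau'})+O(4^{-s}),\qquad 4^{-s}\le2^{-t}.$$
Hence $J^{-1}\omega\cdot v_{\tau''}$ varies by $O(2^{-t})$ within a column. By (2.8), each column is $(t,C)$-covered. Lemma 3, summed with weights $\mu(A_k)/m$, gives
$$\frac1m\sum_k|f_{A_k}|^2\prec \frac1m\,g_t^{A'\cap\tau'}.$$
Finally, $g_t^{A'\cap\tau'}*\psi_\omega*W_{\tau'}\le Cg_t^{A'\cap\tau'}$ by flatness and (2.2). ∎

## 4. A window of controlled complexity

In this section $\mu$ controls the family. Call $A$ **$(t,b)$-light** if $\mu(A\cap\Sigma)\le e^{-b}$ for every $t$-slab $\Sigma$. Both lightness and covering pass to subsets. Lightness passes to larger levels, and covering passes to smaller levels.

**Proposition 7.** *There is a constant $C_*$ with the following property. Suppose that $\ell\ge1$, $B\ge C_*\ell$, and*
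$$\|f\|_{L^p(U)}\ge e^{-\ell},\qquad\|g_S\|_{L^q(U)}\le e^{-C_*B}.$$
*Then there are integers $r\ge0$ and $L\ge B/2$ with $r+8L<S$, and a set $A$ with $\|f_A\|_{L^p(U)}\ge e^{-C_*\ell}$, such that $A$ is*
$$(r,C_*\ell)\text{-covered},\qquad(r+L,B)\text{-light},\qquad(r+8L,C_*B)\text{-covered}.$$

*Proof.* Write $[A]=\|f_A\|_{L^p(U)}$. Within this proof only, regard every set as $(S,b)$-light for every $b$. The constants $C_1,C_2,C_3\geq1$ below are chosen before $C_*$.

By Lemma 6, Lemma 4 and (2.9), there is $C_1$ with the following property. Suppose that $b\ge1$ and $\|g_S\|_{L^q(U)}\le e^{-C_1b}$. If $A,A'$ are as in Lemma 6(a) or (b), and $A'$ is $(t,C_1b)$-light, then
$$\big\|\min(|f_A|,|f_{A'}|)\big\|_{L^p(U)}\le e^{-b}.\tag{4.1}$$
For $t=S$, use $g_S^{A'}\le g_S$ in place of Lemma 4. In particular,
$$[A]\le e^{-b}\quad\text{if $A$ is $(S,b)$-covered}.\tag{4.2}$$
Every $b$ used below is $O(B)$, so the hypothesis on $g_S$ holds when $C_*$ is large.

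We also use an elementary inequality. If $A_1,A_2,\dots$ are disjoint and $\mu(A_i)\le\rho$, then
$$\Big[\bigcup_iA_i\Big]\le3\rho^{1/2-1/p}+\sum_{|i-j|\ge2}\big\|\min(|f_{A_i}|,|f_{A_j}|)\big\|_{L^p(U)}.\tag{4.3}$$
To prove it, separate at each point the largest term and its two neighbours, and use
$$\big\|\max_i|f_{A_i}|\big\|_p^p\le\sum_i\mu(A_i)^q\le\rho^{q-1}.$$
In Steps 1 and 2 we assume $[A]\ge e^{-k}$ with $k\ge1$, and we define $\rho$ by $3\rho^{1/2-1/p}=e^{-k}/4$. Thus $1/\rho\le e^{Ck}$.

**Step 1: a common level.** *If $b\ge C_2k$, there are $t<S$ and $A'\subset A$ with $[A']\ge e^{-C_2k}$ such that $A'$ is $(t,b)$-light and $(t,C_2b)$-covered.*

Label the elements of $A$ as follows. Go through $t=S,S-1,\dots,1$ in this order. As long as some $t$-slab contains unlabelled elements of total mass greater than $e^{-2b}$, give those elements the label $t$. Give the remaining elements the label $0$. Call the label $T_b(\theta)$.

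At most $e^{2b}$ slabs are used in total, so $\{T_b\ge t\}$ is $(t,2b)$-covered. (For $t=0$, one slab covers everything.) For $t<S$, the set $\{T_b\le t\}$ has mass at most $e^{-2b}$ in each $(t+1)$-slab, so it is $(t,b)$-light. For $t=S$ this holds by convention. Define $T_{b'}$ in the same way, with $b'=2C_1b$.

Partition $\{0,\dots,S\}$ into $J\le C/\rho$ consecutive intervals $I_1<\dots<I_J$ such that $A_i=\{T_b\in I_i\}$ has mass at most $\rho$ unless $I_i$ is a singleton. Put
$$t_i=\max I_i,\qquad A_i^+=A_i\cap\{T_{b'}\ge t_i\},\qquad A_i^-=A_i\setminus A_i^+ .$$
The set $A_i^-$ is $(t_i,b')$-light. The set $A_j^-$ is $(t_i,2b)$-covered when $j>i$, and also when $j=i$ and $I_i$ is a singleton.

So (4.1) gives $[A_i^-]\le e^{-2b}$ for the singletons, and it bounds the minima in (4.3) for the other intervals. Therefore
$$\Big[\bigcup_iA_i^-\Big]\le\tfrac14e^{-k}+2J^2e^{-2b}\le\tfrac12e^{-k}.$$
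Hence $[A_i^+]\ge e^{-k}/(2J)$ for some $i$. This set is $(t_i,b)$-light and $(t_i,2b')$-covered. By (4.2), $t_i<S$.

**Step 2: doubling.** *Suppose that $r\le s<S$ and $b\ge C_3k$, and that $A$ is $(r,C_3k)$-light and $(s,b)$-covered. Then $2s-r<S$, and some $A'\subset A$ with $[A']\ge e^{-k-1}$ is $(2s-r,C_1b)$-covered.*

Put $t=\min(2s-r,S)$. By removing heavy slabs one at a time, write $A=A'\sqcup A''$, where $A'$ is $(t,C_1b)$-covered and $A''$ is $(t,C_1b)$-light.

Sort the cubes $\tau\in A''[s]$ by the first coordinate of $v_\tau$. By (2.8), an interval of length $2^{-r}$ accounts for a part of $A''$ of mass at most $Ce^{-C_3k}\le\rho/2$. We can therefore cut $\mathbb R$ into $J\le C/\rho$ intervals of length at least $2^{-r}$, each accounting for mass at most $\rho$.

The parts of $A''$ belonging to nonadjacent intervals satisfy Lemma 6(b). By (4.1) and (4.3),
$$[A'']\le\tfrac14e^{-k}+J^2e^{-b}\le\tfrac12e^{-k}.$$
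Thus $[A']\ge\frac12e^{-k}$, and (4.2) excludes $t=S$.

**Step 3.** Apply Step 1 to $\mathcal D_S$ with $k=\ell$ and $b=b_0:=C_2C_3(C_2^2\ell+2)$. Call the resulting level $r$. Apply Step 1 to the resulting set with $k=C_2\ell$ and $b=B$. Call the new level $r+L$ and the new set $A$.

The covering at level $r$ and the lightness at level $r+L$ give
$$e^{-2C_2^2\ell}\le\mu(A)\le C2^{\max(L,0)}e^{C_2b_0}e^{-B}.$$
So $L\ge B/2$ if $C_*$ is large. Finally, apply Step 2 three times, with $s=r+L$, $r+2L$ and $r+4L$. ∎

We next make the complexity uniform on a grid of levels in the window.

**Lemma 8.** *In the situation of Proposition 7, let $1\le N\le B/2$ be an integer and let $E\ge\ell+N^2\log B$. Put $T=\lceil L/N\rceil$ and $t_i=r+iT$ for $0\le i\le4N$. Then $t_{4N}\le r+8L<S$.*

*After passing to a subset of $A$, we have $\|f_A\|_{L^p(U)}\ge e^{-CE}$, and there are numbers $0\le b_{ij}\le CB$, for $0\le i<j\le4N$, with the following properties.*

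**(i)** *For each $Q\in A[t_i]$, the set $A\cap Q$ is $(t_j,b_{ij}+CE)$-covered, and*
$$\mu(A\cap Q\cap\Sigma)\le e^{-b_{ij}}\mu(A\cap Q)\quad\text{for every $t_j$-slab }\Sigma .$$

**(ii)** *$\sum_ib_{i,i+1}\le C_*B$.*

**(iii)** *For $j\ge N$ we have $\|g^A_{t_j}\|_{L^q(U)}\le Ce^{-cB}$ and $b_{0j}\ge cB-CE$.*

*The constants do not depend on $N$.*

*Proof.* Since $N\le L$, we have $L\le NT\le2L$. Let $A_0$ be the set given by Proposition 7.

For $i<j$ and $Q\in A_0[t_i]$, partition $A_0\cap Q$ by repeatedly removing its intersection with a $t_j$-slab of largest remaining mass. If $\theta$ lies in the piece $Z$, put
$$\beta_{ij}(\theta)=\Big\lfloor\log\frac{\mu(A_0\cap Q)}{\mu(Z)}\Big\rfloor .$$
Inside $Q$, the set $\{\beta_{ij}\le\beta\}$ is $(t_j,\beta+1)$-covered. The set $\{\beta_{ij}\ge\beta\}$ has mass at most $e^{-\beta}\mu(A_0\cap Q)$ in each $t_j$-slab.

Since $A_0$ is $(t_j,C_*B)$-covered, the total mass of $\{\beta_{ij}\ge\beta\}$ is at most $e^{C_*B-\beta}$. We may therefore discard all $\theta$ for which some $\beta_{ij}$ exceeds $CB$, losing at most half of the $L^p(U)$ norm. The vector $(\beta_{ij})$ now takes at most $(CB)^{10N^2}$ values. By the triangle inequality, it is constant on a set $A_1$ with $\|f_{A_1}\|_{L^p(U)}\ge e^{-k}$, where $k=CE$.

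Starting from $A_1$, repeatedly delete the contents of any cube $Q$, of any level $t_i$, whose remaining mass is positive but less than $e^{-3k}\mu(A_0\cap Q)$. Each cube is emptied at most once. So the total mass deleted is at most $(4N+1)e^{-3k}\le e^{-2k}/4$. The remaining set $A$ has $\|f_A\|_{L^p(U)}\ge e^{-k}/2$, and it satisfies (i) with $b_{ij}=(\beta_{ij}-3k)_+$.

Let $\Sigma_i$ be the $t_i$-slab of a fixed hyperplane. By (i),
$$\mu(A\cap\Sigma_{i+1})\le e^{-b_{i,i+1}}\mu(A\cap\Sigma_i).$$
Iterating this and using that $A$ is $(t_{4N},C_*B)$-covered proves (ii).

For $j\ge N$ the set $A$ is $(t_j,B)$-light, so Lemma 4 gives the first part of (iii). By Lemma 3 and (3.1),
$$|f_A|^2\prec_Eg_r^A\prec_{b_{0j}+E}g^A_{t_j}.$$
The second part follows from (2.9). ∎

## 5. Proof of (1.1)

Let $\nu$ be a finitely supported probability measure on the hyperplanes of $\mathbb R^d$. Write $\nu(\tau)$ for the probability that the hyperplane hits $\tau$. For $0\le\eta\le1$, consider the following statement.

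> **P($\eta$).** There is $K<\infty$ such that
> $$\|f\|_p^2\le K\sum_{\theta:\,f_\theta\neq0}\nu(\theta)^{-\eta}\|f_\theta\|_p^2$$
> for all $\phi\in\Phi_d(D)$, all families of all levels, and all $\nu$ with $\nu(\theta)>0$ whenever $f_\theta\ne0$.

Statement P(0) is (1.1). Statement P(1) follows from Lemma 3 with $t=S$ and $b=0$, by convexity and the identity
$$f=\sum_H\nu(\{H\})\sum_{\theta\text{ hit by }H}\frac{f_\theta}{\nu(\theta)} .$$
So (1.1) follows from finitely many applications of the next result.

**Proposition 9.** *There is $\varepsilon=\varepsilon(d,p,D)>0$ such that P($\eta'$) implies P($\eta$) whenever $0\le\eta\le\eta'\le\min(1,\eta+\varepsilon)$.*

The proof occupies the rest of this section. Assume that P($\eta'$) holds with constant $K'\ge1$, and that P($\eta$) fails.

### Setting up

We choose a large power of two $N$, then $\varepsilon$ small in terms of $N$, and then $B$ so large that
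$$E:=1+N^2\log B+\varepsilon B+\log K'\le2\varepsilon B .$$
The constants $C,c$ remain independent of $N,\varepsilon,B,\eta,K'$.

Let $K$ be the best constant in P($\eta$) for families of level at most $S_0$. It is at most $2^{dS_0}$, and it tends to infinity with $S_0$. Fix $S_0$ with $K\ge e^{B^2}$. Choose a nearly extremal $\phi$, family and measure $\nu$, normalized so that
$$\mu(\theta):=K\nu(\theta)^{-\eta}\|f_\theta\|_p^2$$
is a probability measure and $\|f\|_p^2\ge\frac12$.

Put $m_Q=\nu(Q)^\eta$. Then $m_\tau\le m_Q\le1$ for $\tau\subset Q$. Rescale $Q$ and condition $\nu$ on hitting $Q$. The definitions of $K$ and $\mu$ give
$$\|f_A\|_p^2\le m_Q\mu(A),\qquad\|g_S^A\|_q\le K^{-1}m_Q\mu(A)\qquad\text{for all }A\subset Q.\tag{5.1}$$
In particular, $\mu$ controls the family. Proposition 7 and Lemma 8 apply with $U=\mathbb R^n$ and $\ell=1$.

Let $A$ be the resulting set. From now on replace $f_\theta$ and $\mu(\theta)$ by zero for $\theta\notin A$. For $Q\in A[t_i]$ put
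$$F_Q=\frac{|f_Q|^2}{m_Q\mu(Q)},\qquad G_{Q,t}=\frac{g_t^Q}{m_Q\mu(Q)} .$$
By (5.1), Lemmas 3, 4 and 8(i), and the bound $K^{-1}\le e^{-b_{ij}}$, we have for $j>i$
$$\|F_Q\|_q\le1,\qquad F_Q\prec_{b_{ij}+E}G_{Q,t_j},\qquad\|G_{Q,t_j}\|_q\le Ce^{-cb_{ij}}.\tag{5.2}$$

We now use P($\eta'$). There are at most $e^{C_*B}$ hyperplanes that together hit every cube of every $A[t_j]$. Let $\nu_0$ be the uniform measure on them. Given a cube $Q$ meeting $A$, let $\nu'$ be the average of $\nu_0$ and of $\nu$ conditioned on hitting $Q$. For $\tau\in A[t_j]$ with $\tau\subset Q$,
$$K'\nu'(\tau)^{-\eta'}\le K'\Big(\frac{2\nu(Q)}{\nu(\tau)}\Big)^\eta\big(2e^{C_*B}\big)^\varepsilon\le e^{CE}\frac{m_Q}{m_\tau}.\tag{5.3}$$
This has two consequences.

First, take $Q=[0,1)^d$. Then
$$e^{-CE}\le\|f_A\|_p^2\le e^{CE}\sum_{\tau\in A[t_j]}\mu(\tau)\|F_\tau\|_q .$$
So every level $t_j$ contains a cube $\tau$ with $\|F_\tau\|_q\ge e^{-CE}$. Call such a cube *good*.

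Second, let $Q\in A[t_i]$ and $j>i$, and rescale $Q$. In the new coordinates define, for $h\geq0$,
$$\mathcal A_Rh=\big(h^q*R^{-n}\psi(\cdot/R)^p\big)^{1/q}.$$
This operator is monotone and sublinear, and it preserves $L^q$ norms. Hence it preserves the relation $\prec_b$. Also, $\mathcal A_Rg\le Cg$ if $g$ is flat at scale $R$.

By (2.1), we may apply P($\eta'$) to the functions $\psi((\cdot-z)/R)f_\tau$ when $R\ge4^{t_j-t_i}$. With (5.3), this gives the pointwise inequality
$$\mathcal A_RF_Q\le e^{CE}\sum_{\tau\in A[t_j],\,\tau\subset Q}w_\tau\,\mathcal A_RF_\tau,\qquad w_\tau=\frac{\mu(\tau)}{\mu(Q)} .\tag{5.4}$$

### Complexity persists

**Lemma 10.** *If $i<j<k$ and $k-i\ge2(j-i)$, then $b_{ik}\le C(b_{jk}+E)$.*

*Proof.* Rescale a good cube $Q$ of level $t_i$, and take $R=2^{t_k-t_i}$. The functions $G_{\tau,t_k}$ are then flat at scale $R$. By (5.4) and (5.2),
$$\mathcal A_RF_Q\prec_{b_{jk}+E}G:=\sum_{\tau\in A[t_j],\,\tau\subset Q}w_\tau G_{\tau,t_k}.$$
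So $\|G\|_q\ge e^{-C(b_{jk}+E)}$ by (2.9).

On the other hand, $G$ is the square function of level $t_k$ for the family $(m_\tau\mu(Q))^{-1/2}f_\theta$, $\theta\subset\tau\subset Q$. By (5.1), the piece of this family in a cube $\tau'$ of level $t_k$ has squared $L^p$ norm at most $\mu(\tau')/\mu(Q)$. Its square function of level $S$ has $L^q$ norm at most $1/K$. Lemmas 4 and 8(i) give $\|G\|_q\le Ce^{-cb_{ik}}$. ∎

### Complexity grows sublinearly

Since $p<p_d$, we have $d(q-1)<2$. Fix $\kappa$ with
$$\tfrac12<\kappa<1,\qquad\kappa\, d(q-1)\le1,$$
and put $\alpha=\log_2(1/\kappa)<1$.

We use Guth's theorem [G] in the following form. Let $T_{j,k}\subset\mathbb R^n$ be infinite cylinders of radius $\rho$ whose axes make a sufficiently small angle, depending only on $n$, with the $j$th coordinate axis. Then, for $a_{j,k}\ge0$,
$$\int\prod_{j=1}^n\Big(\sum_ka_{j,k}1_{T_{j,k}}\Big)^{1/d}\le C\rho^n\prod_{j=1}^n\Big(\sum_ka_{j,k}\Big)^{1/d}.$$
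Now let $P$ be a ball of radius $R$. Let $h_{j,k}\ge0$ be continuous functions that change by a bounded factor along segments of length $10R$ in the directions of these axes. Then
$$\operatorname{avg}_P\prod_j\Big(\sum_kh_{j,k}\Big)^{1/d}\le C\prod_j\Big(\operatorname{avg}_{3P}\sum_kh_{j,k}\Big)^{1/d}.\tag{5.5}$$
Indeed, on $P$ each $h_{j,k}$ is comparable to a continuous function that is constant in its direction. Approximate that function by a combination of thin cylinders.

**Lemma 11.** *There is a constant $C_4$ such that if $1\le i\le2N$ and $b_{i-1,i}\ge C_4E$, then*
$$b_{i,i+2N}\le CN^\alpha(b_{i,i+1}+E).$$

*Proof.* Rescale a good cube $Q$ of level $t_{i-1}$, and measure all levels from that of $Q$. Thus $t_i$ becomes $T$. Put $R=4^T$.

**Finding transverse cubes.** By (5.4), Lemma 5 and (2.9),
$$\sum_{\tau_1,\dots,\tau_n}w_{\tau_1}\cdots w_{\tau_n}\big\|\min_j\mathcal A_RF_{\tau_j}\big\|_q\ge e^{-CE},$$
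where the $\tau_j$ have level $T$. Each norm in the sum is at most $1$.

Call a tuple *transverse* if each $v_{\tau_j}$ has distance at least $C_52^{-T}$ from the affine hull of the other $d$ points. Here $C_5$ is a large constant fixed below. Any $d$ points lie in a hyperplane. So, by (2.8) and Lemma 8(i), the nontransverse tuples have total weight at most $CC_5e^{-b_{i-1,i}}$.

If $C_4$ is large, some transverse tuple therefore satisfies $\|\min_j\mathcal A_RF_{\tau_j}\|_q\ge e^{-CE}$. Fix it. The functions $G_{\tau_j,2T}$ are flat at scale $R$, so (5.2) and (2.9) give
$$\big\|\min_jG_{\tau_j,2T}\big\|_q\ge e^{-C(b_{i,i+1}+E)}.\tag{5.6}$$

**Adapted coordinates.** The vectors $\gamma_{\tau_1},\dots,\gamma_{\tau_n}$ form a basis of $\mathbb R^n$. Let $|\cdot|_*$ be the Euclidean norm that makes this basis orthonormal.

The $j$th coordinate of $(-v,1)$ in this basis is the $j$th barycentric coordinate of $v$ in the simplex with vertices $v_{\tau_1},\dots,v_{\tau_n}$. The length of its gradient is the reciprocal of the $j$th altitude. Hence
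$$|(x,0)|_*\le\sqrt n\,C_5^{-1}2^T|x|\le2^T|x| .\tag{5.7}$$
In particular, $|\gamma_\tau-\gamma_{\tau_j}|_*\le C/C_5$ for every $\tau\subset\tau_j$. Fix $C_5$ so large that (5.5) applies to these directions in the norm $|\cdot|_*$. Since (5.5) involves only averages, the change of basis costs nothing.

**Iteration.** For $0\le k\le\log_2(2N)$ put $s_k=T+2^kT$, so that $s_{k+1}=2s_k-T$. Let $\Omega_0$ be the unit mass at the origin. Let $\Omega_{k+1}$ be the probability density proportional to $(1+4^{-s_k}|z|_*)^{-d-2}$. As in (2.2), $\Omega_k*\Omega_{k+1}\le C\Omega_{k+1}$. Define
$$Y_{j,k}=G_{\tau_j,s_k}*\Omega_k,\qquad M_k=\Big\|\prod_jY_{j,k}^{1/n}\Big\|_q .$$
We claim that, for $2^k<2N$,
$$M_k\le CM_{k+1}^\kappa.\tag{5.8}$$

Write $Y_{j,k}=\sum_\tau w'_\tau h_\tau$. The sum is over the cubes $\tau\subset\tau_j$ of level $s_k$, and
$$w'_\tau=\frac{\mu(\tau)}{\mu(\tau_j)},\qquad h_\tau=\frac{|f_\tau|^2*W_\tau*\Omega_k}{m_{\tau_j}\mu(\tau)} .$$
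By (5.1), $\|h_\tau\|_q\le1$. Let $P(z)$ be the $|\cdot|_*$-ball of radius $4^{s_k}$ about $z$. For $\beta\geq1$ put
$$X_{j,\beta}(z)=\Big(\operatorname{avg}_{3P(z)}\sum_{\tau\subset\tau_j}w'_\tau h_\tau^\beta\Big)^{1/\beta}.$$
Then $\|X_{j,q}\|_q\le1$.

Define $\beta$ by $1/\beta=\kappa+(1-\kappa)/q$. The condition $\kappa d(q-1)\le1$ says that $q\le n\beta/d$. Use Jensen's inequality, then (5.5) for the functions $w'_\tau h_\tau^\beta$, which is allowed by (2.3), and then Hölder's inequality:
$$\begin{aligned}
\Big(\operatorname{avg}_{P(z)}\prod_jY_{j,k}^{q/n}\Big)^{1/q}
&\le\Big(\operatorname{avg}_{P(z)}\prod_j\Big(\sum_{\tau\subset\tau_j}w'_\tau h_\tau^\beta\Big)^{1/d}\Big)^{d/(n\beta)}\\
&\le C\prod_jX_{j,\beta}(z)^{1/n}\\
&\le C\prod_jX_{j,1}(z)^{\kappa/n}X_{j,q}(z)^{(1-\kappa)/n}.
\end{aligned}$$
Taking $L^q(dz)$ norms gives $M_k\le C\|\prod_jX_{j,1}^{1/n}\|_q^\kappa$.

Next,
$$X_{j,1}\le CY_{j,k}*\Omega_{k+1}\le CG_{\tau_j,s_k}*\Omega_{k+1}.$$
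By (5.7), $\Omega_{k+1}$ changes by a bounded factor under horizontal translations of length at most $2^{s_{k+1}}$. The horizontal case of (2.6) therefore gives
$$|f_\tau|^2*\Omega_{k+1}\le Cg^\tau_{s_{k+1}}*\Omega_{k+1}.$$
Convolve with $W_\tau$, use (2.2), and sum over $\tau$. We obtain $X_{j,1}\le CY_{j,k+1}$, which proves (5.8).

Iterate (5.8) up to the index $k$ with $2^k=2N$. The product of the constants is at most $C^{1/(1-\kappa)}$, and $\kappa^k=(2N)^{-\alpha}$. The last level $s_k$ corresponds to $t_{i+2N}$. By (5.6) and (5.2),
$$e^{-C(b_{i,i+1}+E)}\le M_0\le C\exp\big(-c(2N)^{-\alpha}b_{i,i+2N}\big).\qquad∎$$

### End of the proof of Proposition 9

By Lemma 8(ii), there is $i$ with $N\le i<2N$ and $b_{i,i+1}\le C_*B/N$.

Apply Lemma 10 to the triples $(j-1,j,i)$ for $j=1,\dots,i-1$. With Lemma 8(iii), this gives
$$cB-CE\le b_{0i}\le C^N(b_{i-1,i}+E).$$
Since $E\le2\varepsilon B$, we have $b_{i-1,i}\ge C_4E$ when $\varepsilon$ is small in terms of $N$. So Lemma 11 applies.

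Combine Lemma 8(iii), Lemma 10 for the triple $(0,i,i+2N)$, and Lemma 11:
$$cB-CE\le b_{0,i+2N}\le C(b_{i,i+2N}+E)\le CN^{\alpha}\Big(\frac BN+E\Big).$$
Dividing by $B$ gives $c\le CN^{\alpha-1}+CN^\alpha\varepsilon$. Since $\alpha<1$, this is false when $N$ is large and $\varepsilon$ is then small. Both choices depend only on $d,p,D$. This proves Proposition 9, and hence (1.1). ∎

## 6. Proof of (1.2)

We now know (1.1) in dimension $d$ for every exponent in $(2,p_d)$. Normalize the family so that $\mu(\theta)=C\|f_\theta\|_p^2$ is a probability measure that controls it.

By (2.4), $\|g_S\|_{L^q(U)}\le C\sigma^{1/q}$. Define $B$ by setting the right side equal to $e^{-C_*B}$. It suffices to find $N$ such that
$$\|f\|_{L^p(U)}\le e^{-B/N}$$
whenever $B$ is sufficiently large in terms of $N$. The remaining values of $\sigma$ are covered by (1.1).

Suppose this bound fails. Apply Proposition 7 and Lemma 8 with $\ell=B/N$ and $E=2B/N$, and discard the $f_\theta$ outside the resulting set $A$. Choose $i$ with $N\le i<2N$ and $b_{i,i+1}\le C_*B/N$, and put $t=t_{i+1}$. Then
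$$A\cap Q\ \text{ is }(t,CE)\text{-covered for each }Q\in A[t_i].\tag{6.1}$$
We shall prove that $|f_A|^2\prec_Eg_t^A$, with constants independent of $N$.

**Mixed norms.** Let $\tilde p\in(p,p_d)$ be close to $p$. For a symmetric convex body $\mathcal K$ put
$$\|h\|_{\mathcal K}=\Big\|\big(\operatorname{avg}_{z+\mathcal K}|h|^{\tilde p}\big)^{1/\tilde p}\Big\|_{L^p(dz)}.$$
If $\mathcal K\subset C\mathcal K'$, then $\|h\|_{\mathcal K}\le C\|h\|_{\mathcal K'}$. To see this, insert an average over $\mathcal K'$ and use the concavity of $\lambda\mapsto\lambda^{p/\tilde p}$. Then cover $\mathcal K+\mathcal K'$ by $O(1)$ translates of $\mathcal K'$.

For $Q$ of level $s\le t$ let $\mathcal K_Q=\{z:|z|_Q\le2^{t-s}\}$. After rescaling $Q$, this body is comparable to the ball of radius $2^{t-s}$. By (2.2), $\mathcal K_Q\subset C\mathcal K_{Q'}$ when $Q'\subset Q$. In the original coordinates, $C\mathcal K_Q$ contains the ball of radius $2^t$.

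**The level $t_i$.** Let $Q\in A[t_i]$, and let $A'\subset A\cap Q$ lie in one $t$-slab. Put $h=f_{A'}/\mu(A')^{1/2}$ and $g=g_t^{A'}/\mu(A')$.

Split $h=\sum_{k\ge0}h_k$. Here $h_0$ is the restriction of $h$ to $\{|h|^2\le g\}$, and $h_k$ is its restriction to $\{2^{k-1}g<|h|^2\le2^kg\}$ for $k\ge1$. Lemma 3 gives $\|h_k\|_p\le C2^{-ck}$.

By (2.2) and (2.3), $g$ changes by a bounded factor on translates of $\mathcal K_Q$. With $\vartheta=p/\tilde p$, Hölder's inequality gives
$$\|h_k\|_{\mathcal K_Q}\le C\|2^kg\|_q^{(1-\vartheta)/2}\|h_k\|_p^\vartheta\le C2^{k(1-\vartheta)/2-ck\vartheta}.$$
Fix $\tilde p$, depending only on $d,p,D$, so that this is summable in $k$. Then $\|f_{A'}\|_{\mathcal K_Q}^2\le C\mu(A')$. By (6.1),
$$\|f_Q\|_{\mathcal K_Q}^2\le e^{CE}\mu(Q)\qquad(Q\in A[t_i]).\tag{6.2}$$

**From $t_i$ back to $r$.** Let $Q\in A[t_j]$ with $j<i$, and rescale $Q$. Put $R=2^{t-t_j}\ge4^T$. By (2.1), we may apply (1.1) with exponent $\tilde p$ to the functions $\psi((\cdot-z)/R)f_{Q'}$, where $Q'\subset Q$ has level $t_{j+1}$.

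Square the resulting inequality and take $L^q(dz)$ norms. Since $\psi$ is positive and decays rapidly, we obtain
$$\|f_Q\|_{\mathcal K_Q}^2\le C\sum_{Q'}\|f_{Q'}\|^2_{\mathcal K_Q}\le C\sum_{Q'}\|f_{Q'}\|^2_{\mathcal K_{Q'}}.$$
Iterate this fewer than $2N$ times and use (6.2). Since $E\ge N$ for large $B$,
$$\|f_Q\|^2_{\mathcal K_Q}\le C^{2N}e^{CE}\mu(Q)\le e^{CE}\mu(Q)\qquad(Q\in A[r]).$$

**Conclusion.** Let $Q\in A[r]$ and $V=\{|f_Q|^2>\Lambda g_t^Q\}$. By (2.7) and Hölder's inequality on balls of radius $2^t$,
$$\|f_Q\|_{L^p(V)}\le C(1+\Lambda)^{-(1/p-1/\tilde p)}\|f_Q\|_{\mathcal K_Q}.$$
Thus $|f_Q|^2/\mu(Q)\prec_Eg_t^Q/\mu(Q)$. Convolving with $W_Q$ and summing over $Q$ gives $g_r^A\prec_Eg_t^A$. Since $A$ is $(r,C_*\ell)$-covered, Lemma 3 gives $|f_A|^2\prec_Eg_r^A$.

So $|f_A|^2\prec_Eg_t^A$. By (2.9) and Lemma 8(iii),
$$e^{-CB/N}\le\|g_t^A\|_{L^q(U)}\le Ce^{-cB}.$$
This is false when $N$, and then $B$, is large. This proves (1.2), and completes the induction and the proof of Theorem 1. ∎

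## 7. Proof of Corollary 2

By Hölder's inequality we may assume $p>2$.

Let $\mathcal M$ be a compact subset of a $C^3$ hypersurface with definite second fundamental form. After rigid motions, $\mathcal M$ is covered by finitely many small pieces of graphs of functions in some $\Phi_d(D)$. To extend a local graphing function to $\mathbb R^d$, cut off its difference from its quadratic Taylor polynomial.

Let $0<\delta\le1$, and let $\xi_k\in\mathcal M$ be finitely many points, with at most $M$ in any ball of radius $\delta/2$. Let $X$ be a ball of radius $\rho\ge\delta^{-2}$ centred at $z_0$. Multiply $\sum a_ke^{2\pi i\xi_k\cdot z}$ by $\psi((z-z_0)/\rho)$, and split the points into $O(M)$ sets that are $\delta$-separated. The flexible form of (1.1) and Cauchy–Schwarz give
$$\Big(\operatorname{avg}_X\Big|\sum_ka_ke^{2\pi i\xi_k\cdot z}\Big|^p\Big)^{1/p}\le C_{\mathcal M,p}M^{1/2}\Big(\sum_k|a_k|^2\Big)^{1/2}.\tag{7.1}$$

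**(a)** For $R\ge1$, apply (7.1) to the unit sphere with $\delta=R^{-1/2}$, and dilate. For $R<1$ there are $O(M)$ points in total, and Cauchy–Schwarz suffices.

**(b)** Let $u$ have frequencies in a ball of large radius $\lambda$. In the variables $(\lambda x,\lambda^2t)$, the frequencies of $e^{it\Delta}u$ are $c_{\mathbb T}/\lambda$-separated points on a fixed compact piece of a paraboloid. Then (7.1) bounds the $L^p$ average over $|x|\le\lambda$, $0\le t\le1$. By periodicity in $x$, this is the desired estimate, with a constant independent of $\lambda$. The general case follows by density.

**(c)** The frequencies of an eigenfunction form a finite subset of a sphere. Dilate it to the unit sphere and choose $\delta$ so small that $M=1$. Then let the radius of $X$ tend to infinity in (7.1).

**(d)** Let $Y_0$ be the closure of the continuous functions on $\mathbb T^{1+d}$ in the norm
$$\|\chi\|_Y=\sup_{\|u\|_2=1}\|\chi e^{it\Delta}u\|_{L^2(\mathbb T^{1+d})}.$$
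We may shrink and translate $\Omega$ so that it lies within one time period. Burq and Zhu [BZ, Theorem 1.8] prove the estimate in (d) for bounded $V$, provided that $V$ and $1_\Omega$ belong to $Y_0$. By (b) and Hölder's inequality, $\|\chi\|_Y\le C\|\chi\|_{L^r}$ for $d+2<r<\infty$. Hence every bounded function belongs to $Y_0$. ∎

**Remark.** Córdoba and Latorre also ask whether
$$\Big\|\sum_j a_je^{2\pi i(t_jx+t_j^2y)}\Big\|_{L^p([0,1]^2)}\le C\|a\|_{\ell^2}$$
for $4<p<6$ and all $1$-separated real $t_j$. For integers this is the theorem of [DFGGL]. For real frequencies it is false. Take $t_j=4\sqrt{jN}$ and $a_j=1$ for $N\le j<2N$. The sum has size comparable to $N$ when $0\le x\le c/N$ and $\operatorname{dist}(y,(16N)^{-1}\mathbb Z)\le c/N^2$. Its $L^p$ norm is therefore at least $cN^{1-2/p}$, which is not $O(N^{1/2})$ when $p>4$.

## References

- [B1] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I*, Geom. Funct. Anal. 3 (1993), 107–156.
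- [B2] J. Bourgain, *Eigenfunction bounds for the Laplacian on the n-torus*, Int. Math. Res. Not. 1993, 61–66.
- [BD] J. Bourgain and C. Demeter, *The proof of the ℓ² decoupling conjecture*, Ann. of Math. 182 (2015), 351–389.
- [BZ] N. Burq and H. Zhu, *Observability of Schrödinger propagators on tori in rough settings*, arXiv:2509.23965.
- [CDW] A. Cushman, C. Demeter and S. Wu, *Diameter-free reverse inequalities and superorthogonality*, arXiv:2609.13105.
- [CL] A. Córdoba and E. Latorre, *Radial multipliers and restriction to surfaces of the Fourier transform in mixed-norm spaces*, arXiv:1601.03870.
- [DFGGL] Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, *Sharp Strichartz estimates on the one-dimensional torus*, arXiv:2609.18670.
- [Du] J. Du, *Parabola decoupling inequalities with constant loss*, arXiv:2612.14426.
- [G] L. Guth, *The endpoint case of the Bennett–Carbery–Tao multilinear Kakeya conjecture*, Acta Math. 205 (2010), 263–286.
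- [GIOW] L. Guth, A. Iosevich, Y. Ou and H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020), 779–830.
- [GMW] L. Guth, D. Maldague and H. Wang, *Improved decoupling for the parabola*, J. Eur. Math. Soc. 26 (2024), 875–917.
- [HK] S. Herr and B. Kwak, *Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$*, Forum Math. Pi 12 (2024).
- [KV] R. Killip and M. Vişan, *Scale invariant Strichartz estimates on tori and applications*, Math. Res. Lett. 23 (2016), 445–472.
- [LY] Z. K. Li and P.-L. Yung, *An improved high-low method for the parabola*, arXiv:2609.33949.
- [P] D. Pezzi, *Sharp eigenfunction bounds on the torus for large p*, arXiv:2603.10927.
- [WX] M. Wang and Y. Xiong, *Strichartz estimates on two-dimensional irrational tori*, arXiv:2610.09689.
- [XZ] G. Xie and C. Zhang, *Sharp bounds for toral eigenfunctions and threefold additive energy on circles*, arXiv:2610.37423.
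- [Z] A. Zygmund, *On Fourier coefficients and transforms of functions of two variables*, Studia Math. 50 (1974), 189–201.
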